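# Ihara's question on the pro-$p$ fundamental group of $\mathbb P^1\smallsetminus\{0,1,\infty\}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every prime $p$, the outer Galois action on the pro-$p$ fundamental group of $\mathbb P^1\smallsetminus\{0,1,\infty\}$ cuts out the maximal pro-$p$ extension of $\mathbb Q(\mu_{p^\infty})$ unramified outside $p$. This answers a question of Ihara and Anderson–Ihara, previously settled for odd regular primes.

## 1. Introduction

Let $\pi$ be the pro-$p$ fundamental group of $\mathbb P^1_{\overline{\mathbb Q}}\smallsetminus\{0,1,\infty\}$. It classifies the dessins d'enfants whose monodromy group is a $p$-group. Consider two fields:

- $\Omega_{\rm Ih}$, the fixed field of the kernel of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)\to\operatorname{Out}(\pi)$;
- $\Omega_{\max}$, the maximal pro-$p$ extension of $\mathbb Q(\mu_{p^\infty})$ unramified outside $p$.

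Ihara [Ih] proved that $\Omega_{\rm Ih}\subseteq\Omega_{\max}$. *Ihara's question* asks whether equality holds [AI, p. 272].

**Previous results.** Anderson and Ihara [AI] showed that $\Omega_{\rm Ih}$ is generated by their higher circular $p$-units. Sharifi [Sh1] proved equality for odd regular primes, assuming the Deligne–Ihara conjecture. That conjecture was then proved by Hain–Matsumoto [HM] and Brown [Br]. Recent accounts [Is, R1, R2] record odd regular primes as the known case. To my knowledge, equality was not known for any irregular prime, nor for $p=2$.

**Theorem 1.** *For every prime $p$, we have $\Omega_{\rm Ih}=\Omega_{\max}$.*

In particular, the higher circular $p$-units are explicit generators of $\Omega_{\max}$.

**Method.** Jagadeesan [J] studies the Galois action on a restricted class of dessins by pulling back along $t=4z/(z+1)^2$. This operation is Galois equivariant because $t$ is defined over $\mathbb Q$. On monodromy it is the product with a fixed representation. We use this pull-back to obtain the geometric input for $p=2$. For odd $p$ the geometric input is Brown's theorem. On the arithmetic side, we take products with the cyclotomic tower (§3) and with a fixed Artin representation (§5).

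The proof attaches a system of cocycles to each Galois element that mixed Tate representations fail to detect. We show that these cocycles vanish, using Waldschmidt's theorem on $p$-adic logarithms and the principal ideal theorem.

Section 7 uses Beilinson–Kato classes. It is needed only if Greenberg's conjecture fails for $\mathbb Q(\mu_p)^+$. Thus §§2–6 alone prove Theorem 1 for $p=2$ and for all primes satisfying Vandiver's conjecture, which include all $p<2^{31}$ [HHO].

**Notation.** Let $\mathcal G$ be the Galois group over $\mathbb Q$ of the maximal extension $\mathbb Q_S$ unramified outside $\{p,\infty\}$. For $F\subset\mathbb Q_S$, write $H^i(F,-)$ for the cohomology of $\operatorname{Gal}(\mathbb Q_S/F)$. Put
$$K_n=\mathbb Q(\mu_{2p^{n+1}}),\quad G=\operatorname{Gal}(\mathbb Q_S/K_\infty),\quad \Gamma=\mathcal G/G,\quad \Lambda=\mathbb Z_p[[\Gamma]],\quad E=\overline{\mathbb Q}_p .$$
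Let $\chi:\Gamma\cong\mathbb Z_p^\times$ be the cyclotomic character. Let $\gamma$ generate $\operatorname{Gal}(K_\infty/K_0)$, and put $\omega_n=\gamma^{p^n}-1$. Let $D\subset\mathcal G$ be a decomposition group at $p$. Since $p$ is totally ramified in $K_\infty$, we have $\mathcal G=GD$.

Let $X$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $K_\infty$. The prime above $p$ splits completely in this extension, since it is principal in each $K_n$. By [FW], $X$ is finitely generated over $\mathbb Z_p$. It is zero when $p=2$ or $p$ is regular.

Let $\mathcal K$ be the finite set of characters of $\Gamma$ occurring in $X\otimes E$. Fix a prime $q\nmid 2p(p-1)$ so large that
$$\kappa/\kappa'\ne\chi^n\quad\text{and}\quad\kappa\kappa'/\chi\neq\chi^n\qquad(\kappa,\kappa'\in\mathcal K,\ 0\ne n\in q\mathbb Z).\tag{1}$$

## 2. Tate representations

A *Tate representation* is a finite-dimensional continuous $\mathbb Q_p$-representation $V$ of $\mathcal G$ with a finite decreasing filtration $(V^n)_{n\in q\mathbb Z}$ such that $V^n/V^{n+q}$ is a sum of copies of $\mathbb Q_p(n)$. This class is closed under sums, tensor products, duals and subquotients.

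Let $N$ be the common kernel of all Tate representations, $\Omega$ its fixed field, and $H=\mathcal G/N$. The character $\chi^q$ is faithful on $\Gamma$, and $G$ acts unipotently on Tate representations. Hence $K_\infty\subseteq\Omega\subseteq\Omega_{\max}$. We will prove the following.

**Theorem 2.** $\Omega=\Omega_{\max}$.

Theorem 1 follows from this and Lemma 2.2.

Let $\mathfrak A$ be the free associative graded $\mathbb Q_p$-algebra with one generator $\sigma_n$ in each odd positive degree $n\in q\mathbb Z$. Let $\mathrm{MT}$ be the category of mixed Tate motives over $\mathbb Z$ if $p$ is odd, and over $\mathbb Z[1/2]$ if $p=2$. The next lemma is a variant of an argument in [HM].

**Lemma 2.1.** *Tate representations are equivalent to finite-dimensional $q\mathbb Z$-graded $\mathfrak A$-modules. Each one factors through the $p$-adic realization map from $\mathcal G$ to the $\mathbb Q_p$-points of the Tannakian group of $\mathrm{MT}$.*

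*Proof.* Tate representations form a Tannakian category with group $U'\rtimes\mathbb G_m$, where $U'$ is pro-unipotent. The graded pieces of $H^1(U')$ are the groups $H^1(\mathbb Q,\mathbb Q_p(n))$ for positive $n\in q\mathbb Z$.

The objects of $\mathrm{MT}$ built from the $\mathbb Q(n)$ with $n\in q\mathbb Z$ have group $U\rtimes\mathbb G_m$. By [DG], $U$ is free on the duals of the spaces $K_{2n-1}(\mathbb Z)\otimes\mathbb Q$ for positive $n\in q\mathbb Z$. These have dimension $1$ for odd $n$ and $0$ for even $n$.

Realization gives a graded map $U'\to U_{\mathbb Q_p}$. By Soulé's theorem [So] it is an isomorphism on $H^1$. Since $U$ is free, it is an isomorphism. ∎

**Lemma 2.2.** $\Omega\subseteq\Omega_{\rm Ih}$.

*Proof.* Let $\sigma$ fix $\Omega_{\rm Ih}$. At the base point $\overrightarrow{01}$, it acts on the standard generators by
$$x\mapsto x^{\chi(\sigma)},\qquad y\mapsto f^{-1}y^{\chi(\sigma)}f,$$
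where $f\in[\pi,\pi]$ describes its action on the path from $\overrightarrow{01}$ to $\overrightarrow{10}$. This automorphism is inner. Hence $\chi(\sigma)=1$ and $f\in y^{\mathbb Z_p}x^{\mathbb Z_p}\cap[\pi,\pi]=\{1\}$. So $\sigma$ fixes all pro-$p$ paths from $\overrightarrow{01}$ to $\overrightarrow{10}$.

Suppose $p$ is odd. Brown [Br] proved that the Tannakian group of $\mathrm{MT}$ acts faithfully on this path torsor, so Lemma 2.1 gives the result.

Suppose $p=2$. Pull back along the étale double cover
$$t=4z/(z+1)^2:\ \mathbb P^1\smallsetminus\{0,\pm1,\infty\}\longrightarrow\mathbb P^1\smallsetminus\{0,1,\infty\}.$$
The two base points lift to $\frac14\overrightarrow{01}$ and $2\overrightarrow{10}$. Pro-$2$ paths between these lifts inject equivariantly into paths downstairs, so $\sigma$ fixes them.

The function $1+z$ maps these paths to paths from $1$ to $2$ in $\mathbb G_m$. Thus $\sigma$ fixes all $2$-power roots of $2$, and we may rescale the tangent vectors. So $\sigma$ fixes all pro-$2$ paths from $\overrightarrow{01}$ to $\overrightarrow{10}$ on the four-punctured line. Deligne [De] proved that the Tannakian group of $\mathrm{MT}$ acts faithfully on that torsor, and Lemma 2.1 applies again. ∎

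All finite modules below are $p$-primary.

**Lemma 2.3.** *Every finite $H$-module is a quotient of a stable lattice in a Tate representation.*

*Proof.* It suffices to treat the module of functions $H/U\to\mathbb Z/p^j$, with $U$ open and normal. By compactness, $U$ contains the kernel of one Tate representation $r:H\to\mathrm{GL}_d(\mathbb Z_p)$.

Polynomials over $\mathbb Q_p$ of degree at most $m$ in the entries of $r$ give a space of functions on $H$. Under translation, this space is a Tate representation. Consider the functions in it that are $\mathbb Z_p$-valued and whose reduction modulo $p^j$ factors through $H/U$. They form a stable lattice. By Mahler's approximation theorem on $\mathbb Z_p^{d^2}$, this lattice surjects onto our module for large $m$. ∎

## 3. Cocycles attached to elements of $N$

From now on, a *representation* means a finite-dimensional continuous $E$-representation of $H$, defined over a finite extension of $\mathbb Q_p$. We extend scalars without comment.

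For a $\mathcal G$-module $A$, put
$$Z(A)=\{\text{continuous cocycles }G\to A\text{ that vanish on }D\cap G\}.$$
The formula $(d\cdot f)(g)=d\,f(d^{-1}gd)$ defines an action of $D/(D\cap G)=\Gamma$ on $Z(A)$.

Setting $f(gd)=f(g)$ identifies $Z(A)^\Gamma$ with the cocycles on $\mathcal G$ that vanish on $D$. The same holds for an open subgroup of $\Gamma$ and its preimages in $\mathcal G$ and $D$.

The functor $Z$ is left exact, and $Z(A)=\operatorname{Hom}(X,A)$ if $G$ acts trivially. The image of $G$ in $H$ is pro-$p$. Hence $Z$ takes finite $H$-modules to finite groups, lattices to finitely generated $\mathbb Z_p$-modules, and representations to finite-dimensional spaces.

Write $A^*=A^\vee(1)$ for the Tate dual, and
$$H^i_{\rm Iw}(A)=H^i(\mathcal G,A\otimes\Lambda)=\varprojlim H^i(K_n,A).$$
Let $\mathcal U(A)\subseteq H^1(G,A)$ be the union over $n$ of the images of $H^1_{\rm Iw}(A)\to H^1(K_n,A)\to H^1(G,A)$.

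**Lemma 3.1.** *For finite $H$-modules $A$, the group $H^2_{\rm Iw}(A)$ is finite, and there is a natural, perfect, $\Gamma$-invariant pairing*
$$\langle\ ,\ \rangle:\ H^1(G,A)/\mathcal U(A)\ \times\ Z(A^*)\longrightarrow\mathbb Q_p/\mathbb Z_p .$$

*Proof.* By Poitou–Tate duality, $H^2(K_n,A)$ is dual to the compactly supported group $H^1_c(K_n,A^*)$. The field $K_n$ is totally imaginary and has one place above $p$. So a class in $H^1_c$ is a global cocycle together with one local trivialization, modulo coboundaries. It has a unique representative whose trivialization is zero. Thus $H^1_c(K_n,A^*)=Z(A^*)[\omega_n]$. In the limit, $H^2_{\rm Iw}(A)$ is dual to the finite group $Z(A^*)$.

Multiplication by $\omega_n$ on $A\otimes\Lambda$ gives an exact sequence
$$H^1_{\rm Iw}(A)\to H^1(K_n,A)\to H^2_{\rm Iw}(A)[\omega_n]\to0.$$
Restriction to $K_{n+1}$ corresponds to multiplication by $\omega_{n+1}/\omega_n$ on the left and to inclusion on the right. The direct limit gives $H^1(G,A)/\mathcal U(A)\cong H^2_{\rm Iw}(A)$. ∎

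Since $N$ acts trivially on $H$-modules, a class in $H^1$ can be evaluated at any $\nu\in N$.

**Lemma 3.2.** *For finite $H$-modules $A$, every class in $\mathcal U(A)$ vanishes on $N$.*

*Proof.* We show that the $\Lambda$-linear map $\mathrm{ev}_\nu:H^1_{\rm Iw}(A)\to A\otimes\Lambda$ is zero.

First replace $A$ by a lattice $T$ in a Tate representation. For large $n\in q\mathbb Z$, any extension of $\mathbb Q_p$ by $T(n)\otimes\mathbb Q_p$ is a Tate representation. Hence every cocycle $\mathcal G\to T(n)$ vanishes on $N$. The image of $\mathrm{ev}_\nu$ therefore vanishes under all the corresponding specializations of $\Lambda$. There are infinitely many of these on each component of $\Lambda[1/p]$, so $\mathrm{ev}_\nu=0$.

For finite $A$, choose $0\to T'\to T\to A\to0$ by Lemma 2.3. The group $H^2_{\rm Iw}(T')/p$ embeds in the finite group $H^2_{\rm Iw}(T'/p)$. So $H^2_{\rm Iw}(T')$ is finitely generated over $\mathbb Z_p$, and $H^1_{\rm Iw}(T)\to H^1_{\rm Iw}(A)$ has finite cokernel. Thus $\mathrm{ev}_\nu$ has finite image. But $A\otimes\Lambda$ has no nonzero finite $\Lambda$-submodule. ∎

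Fix a generator of $\mathbb Z_p(1)$, and so identify $A^*$ with $A^\vee$ as groups. By the two lemmas, for $\nu\in N$ and $\alpha\in A^*$ there is a unique $\theta_\nu(\alpha)\in Z(A^*)$ such that
$$\langle u,\theta_\nu(\alpha)\rangle=\alpha(u(\nu))\qquad\text{for all }u\in H^1(G,A).\tag{2}$$
This defines a natural transformation $\theta_\nu:B\to Z(B)$ on finite $H$-modules $B$. By taking limits, we extend $\theta_\nu$, the pairing and (2) to lattices and representations.

**Lemma 3.3.** *If $\theta_\nu=0$ on finite $H$-modules for all $\nu\in N$, then $\Omega=\Omega_{\max}$.*

*Proof.* Otherwise there is a nonzero continuous homomorphism $N\to\mathbb F_p$. It extends to $\operatorname{Gal}(\mathbb Q_S/L)$ for some finite Galois extension $L\subset\Omega$ of $\mathbb Q$. Shapiro's lemma gives a class in $H^1(\mathcal G,\mathbb F_p[\operatorname{Gal}(L/\mathbb Q)])$ that does not vanish on $N$. This contradicts (2). ∎

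If $X=0$, then $Z=0$ and Theorem 2 is proved. **We assume from now on that $X\neq0$.** In particular $p\ge5$.

For a representation $V$, define the space of *liftable* cocycles by
$$Z^\infty(V)=\bigcap_{V'\twoheadrightarrow V}\operatorname{im}\big(Z(V')\to Z(V)\big),$$
where $V'$ runs over representations. Fibre products show that $Z^\infty$ is a subfunctor of $Z$. They also show, by finite-dimensionality, that the intersection is attained at a single $V'$. Consequently $Z^\infty$ preserves surjections. It is $\Gamma$-stable and commutes with twists by characters of $\Gamma$. By naturality,
$$\theta_\nu(V)\subseteq Z^\infty(V).\tag{3}$$

## 4. The cocycles vanish on $N$

If $V$ is a Tate representation, every character occurring in $Z(V)$ has the form $\chi^n\kappa^{-1}$ with $n\in q\mathbb Z$ and $\kappa\in\mathcal K$. By (1), it determines $\kappa$. The following is proved in §7.

**Proposition 4.1.** *If $V$ is a Tate representation and $\chi^n\kappa^{-1}$ occurs in $Z^\infty(V)$, then $\kappa$ is even.*

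**Proposition 4.2.** *For every finite $H$-module $B$, every $b\in B$ and every $\nu\in N$, the cocycle $\theta_\nu(b)$ vanishes on $N$.*

*Proof.* By Lemma 2.3 and (3), it suffices to show that elements of $Z^\infty(V)$ vanish on $N$ when $V$ is a Tate representation. By (2) and (3), it suffices to show that $Z^\infty(V)$ pairs trivially with $Z^\infty(V^*)=Z^\infty(V^\vee)(1)$.

The pairing is $\Gamma$-invariant. If it is nonzero, there are characters $\chi^n\kappa^{-1}$ in $Z^\infty(V)$ and $\chi^{n'}\kappa'^{-1}$ in $Z^\infty(V^\vee)$ whose product is $\chi^{-1}$. By (1), $\kappa\kappa'=\chi$. So one of $\kappa,\kappa'$ is even and the other is odd.

If $X^+$ is finite, this is impossible because $\mathcal K$ contains no even character. In general it is impossible by Proposition 4.1. ∎

This is the only use of Proposition 4.1.

## 5. Characters of finite order do not occur

We use the $p$-adic Waldschmidt–Masser theorem ([Wa]; see [Da, Theorem 1.6], whose $p$-adic form is proved there).

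**Theorem (Waldschmidt–Masser).** *Let $\mathcal V,\mathcal X$ be $\mathbb Q$-vector spaces of dimensions $\ell,d\geq 1$. Let $b$ be a bilinear form on $\mathcal V\times\mathcal X$ with values in the $\mathbb Q$-span of $p$-adic logarithms of algebraic numbers. Suppose that $b(\mathcal V',\mathcal X')=0$ implies*
$$\dim\mathcal V'/\ell+\dim\mathcal X'/d\le1$$
*for all subspaces $\mathcal V',\mathcal X'$. Then the matrix of $b$ has rank at least $\ell d/(\ell+d)$.*

For $m\ge1$, put $k=\mathbb Q(\mu_{p^{m+1}},p^{1/p})$ and
$$\Delta=\operatorname{Gal}(k/\mathbb Q)=(\mathbb F_p\rtimes\mathbb F_p^\times)\times\mathbb Z/p^m.$$
The elements $1-\zeta_{p^n}$ are norm-compatible, and $p=\prod_a(1-\zeta_p^a)$. So the Kummer class of $p$ lies in $\mathcal U(\mu_p)$, and $k\subset\Omega$ by Lemma 3.2.

Let $\rho$ be the irreducible $(p-1)$-dimensional representation of $\mathbb F_p\rtimes\mathbb F_p^\times$. Let $\varepsilon\in\mathbb Q[\Delta]$ be the central idempotent belonging to the representations $\rho\otimes\psi$ with $\psi$ of exact order $p^m$. Put
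$$R_m=\varepsilon E[\Delta](1),\qquad d=\dim R_m .$$

**Lemma 5.1.** *We have $\dim H^1(\mathbb Q,R_m)=d/2$. If $F\subset\mathbb Q_S$ has degree $s\ge3$ and a place $\mathfrak p$ with $F_{\mathfrak p}=\mathbb Q_p$, then the image of $H^1(F,R_m)\to H^1(F_{\mathfrak p},R_m)$ has dimension greater than $d/2$.*

*Proof.* Since $\mathbb Q_p(p^{1/p})$ is not abelian over $\mathbb Q_p$, the algebra $k\otimes\mathbb Q_p$ is a field. Hence $k$ and $F$ are linearly disjoint, and $\mathfrak p$ gives an embedding $\iota:kF\to k\otimes\mathbb Q_p$. Shapiro's lemma and Kummer theory give
$$H^1(F,R_m)=\varepsilon\big(\mathcal O_{kF}[1/p]^\times\otimes E\big).$$

Put $\mathcal V=\varepsilon(\mathcal O_{kF}^\times\otimes\mathbb Q)$ and $\mathcal X=\varepsilon\mathbb Q[\Delta]$. Complex conjugation has trace zero on each $\rho\otimes\psi$. So in Dirichlet's unit theorem, each real place of $F$ contributes half the character of $\mathcal X$ to $\mathcal V$, and each complex place contributes the whole character. Thus
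$$\mathcal V^{\oplus2}\cong\mathcal X^{\oplus s}.\tag{4}$$
For $F=\mathbb Q$ this gives the first assertion, because inverting $p$ in $k$ adds only a trivial representation.

Consider $b(u,x)=\log_p\iota(x\cdot u)$. The logarithm is injective on units modulo torsion, so $b(\mathcal V',\mathcal X')=0$ means that $\mathcal X'$ annihilates $\mathcal V'$. We may then enlarge $\mathcal X'$ to a left ideal $\mathcal Xe$, with $e$ idempotent. By (4), the kernel of $e$ on $\mathcal V$ has relative dimension $1-\dim(\mathcal Xe)/d$.

The Waldschmidt–Masser theorem therefore applies with $\ell=sd/2$. It gives rank at least $sd/(s+2)$, which exceeds $d/2$. This rank is the dimension of the $\mathbb Q_p$-span of $\log_p\iota(\mathcal V)$, so it bounds the dimension of the local image from below. ∎

**Proposition 5.2.** *If a representation $V$ has finite image, then no character of finite order occurs in $Z^\infty(V)$.*

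*Proof.* By twisting, it suffices to show $Z^\infty(V)^\Gamma=0$. We may take $V$ to be the algebra of $E$-valued functions on $\operatorname{Gal}(L/\mathbb Q)$, where $K_0\subseteq L\subset\Omega$ and $L/\mathbb Q$ is finite Galois.

Suppose $0\ne f\in Z^\infty(V)^\Gamma$. Extend $f$ to a cocycle on $\mathcal G$ that vanishes on $D$. By Shapiro's lemma, its class is an everywhere unramified homomorphism $\operatorname{Gal}(\mathbb Q_S/L)\to E$, and so is zero. Thus $f(g)=ge-e$ with $e\in V^D$ nonconstant. We regard $e$ as a function on the places of $L$ above $p$.

Take $R=R_m$ with $m$ so large that the trivial character occurs in neither $Z(V\otimes R)$ nor $Z((V\otimes R)^*)$. This is possible because the characters that occur are members of a fixed finite set, multiplied by characters of order $p^m$. Let $\mathcal E$ be the image of
$$H^1(L,R)=H^1(\mathbb Q,V\otimes R)\longrightarrow H^1(\mathbb Q_p,V\otimes R)=\bigoplus_{w\mid p}H^1(L_w,R).$$

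*Step 1: multiplication by $e$ preserves $\mathcal E$.* Let $x:\mathcal G\to V\otimes R$ be a cocycle. Its class on $G$ is $\Gamma$-invariant, so it pairs trivially with $Z((V\otimes R)^*)$. By (2), $x$ vanishes on $N$. Using the multiplication of $V$, the formula
$$g(r,v)=(gr+x(g)\cdot gv,\ gv)$$
therefore makes $V'=(V\otimes R)\oplus V$ a representation of $H$.

Lift $f$ to an element $f'$ of the generalized eigenspace of $Z(V')$ for the trivial character. By the choice of $m$, this eigenspace injects into $Z(V)$, so $f'$ is $\Gamma$-invariant. Extend $f'$ to a cocycle on $\mathcal G$ that vanishes on $D$. Then
$$g\longmapsto g(0,e)-(0,e)-f'(g)$$
is a cocycle on $\mathcal G$ with values in $V\otimes R$. Its restriction to $D$ is $x\cdot e$, as required.

*Step 2: the contradiction.* The functions on $\{w\mid p\}$ that preserve $\mathcal E$ form a Galois-stable unital algebra containing $e$. This algebra consists of the functions constant on the blocks of a Galois-stable partition with $s>1$ blocks. The number of places above $p$ is a power of $p$, so $s\ge p\geq 3$.

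Let $F$ be the fixed field of the stabilizer of one block. Then $[F:\mathbb Q]=s$. The block is the set of places above a single place $\mathfrak p$ of $F$, and $F_{\mathfrak p}=\mathbb Q_p$.

Let $u\in H^1(F,R)$. Multiply its localization by the indicator function of the block. The result lies in $\mathcal E$ and is fixed by $\operatorname{Gal}(L/F)$. By averaging, it is the localization of some $u'\in H^1(F,R)$. So $u'$ agrees with $u$ at $\mathfrak p$ and vanishes at the other places above $p$. Hence $\operatorname{cor}_{F/\mathbb Q}u'$ has localization $u_{\mathfrak p}$.

The image of $H^1(F,R)$ at $\mathfrak p$ is therefore contained in the image of $H^1(\mathbb Q,R)$. This contradicts Lemma 5.1. ∎

## 6. Proof of Theorem 2

Fix $\nu\in N$. For open normal $U\subseteq H$, put
$$T_U=\mathbb Z_p[H/U],\qquad V_U=T_U\otimes\mathbb Q_p,\qquad f_U=\theta_\nu(1)\in Z(T_U).$$
The $f_U$ are compatible under the projections. By naturality and Lemma 3.3, it suffices to show that every $f_U$ is zero.

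Let $M_U\subseteq Z(V_U)$ be the $\mathbb Q_p[\Gamma]$-span of $f_U$. Its elements vanish on $N$, by Proposition 4.2. No character of finite order occurs in it, by (3) and Proposition 5.2. In particular, each $\omega_n$ is invertible on $M_U$.

Fix $n$, and put $h_U=\omega_n^{-1}f_U\in M_U$. These elements are again compatible. Let $\bar h_U\in Z(V_U/T_U)$ be the reduction of $h_U$.

*Claim: the class of $\bar h_U$ in $H^1(G,V_U/T_U)$ is zero.*

Since $\omega_n\bar h_U=0$, the cocycle $\bar h_U$ extends to a cocycle on $H_n=\operatorname{Gal}(\Omega/K_n)$ that vanishes on the decomposition group. By compatibility we may assume $U\subseteq H_n$. Fixed coset representatives for $H_n$ in $H$ decompose $V_U/T_U$ into copies of $(\mathbb Q_p/\mathbb Z_p)[H_n/U]$, compatibly in $U$.

For each copy, Shapiro's lemma gives a character $x_U:U\to\mathbb Q_p/\mathbb Z_p$ that is trivial on all decomposition groups above $p$. Projection corresponds to corestriction. Hence for $U'\subseteq U$,
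$$x_U=x_{U'}\circ\operatorname{Ver},$$
where $\operatorname{Ver}$ is the transfer.

Let $L$ be the fixed field of $U$. Let $L'$ be the maximal abelian extension of $L$ inside $\Omega$ in which all places above $p$ split completely. Define $L''$ from $L'$ in the same way. These extensions are unramified, hence finite, and they are Galois over $\mathbb Q$.

The commutator subgroup of $\operatorname{Gal}(L''/L)$ is $\operatorname{Gal}(L''/L')$. By Furtwängler's principal ideal theorem, the transfer $\operatorname{Gal}(L'/L)\to\operatorname{Gal}(L''/L')$ is trivial. For $U'=\operatorname{Gal}(\Omega/L')$, the character $x_{U'}$ factors through $\operatorname{Gal}(L''/L')$. Thus $x_U=0$, which proves the claim.

The group $\Gamma$ acts on the coboundaries in $Z(V_U)$ through a finite quotient. So $M_U$ injects into $H^1(G,V_U)$. Let $M_U^0\subseteq M_U$ be the set of elements whose class comes from $H^1(G,T_U)$.

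By Shapiro's lemma, $H^1(G,T_U)$ is a finite sum of groups $\operatorname{Hom}(G',\mathbb Z_p)$ with $G'$ open in $G$. Hence $M_U^0$ contains no $\mathbb Q_p$-line, and so it is finitely generated over $\mathbb Z_p$.

The claim says that $f_U\in\omega_nM_U^0$ for every $n$. Since $\omega_n\to0$ on $M_U^0$, we get $f_U=0$. ∎

## 7. Proof of Proposition 4.1

We use Iwasawa's theorem that the plus part of the pro-$p$ abelianization of $G$ is a finitely generated torsion $\Lambda$-module. It gives
$$H^1(\mathbb Q,E(a))=0\quad\text{for all but finitely many even characters }a\text{ of }\Gamma.\tag{5}$$

Let $\kappa$ be an odd character of $\Gamma$, and let $z\in Z(E)=\operatorname{Hom}(X,E)$ transform by $\kappa^{-1}$. Then $z$ extends to a cocycle $\mathcal G\to E(\kappa)$ that vanishes on $D$. It defines an extension
$$0\to E(\kappa)\to V_z\to E\to0,$$
which is uniquely split over $D$. The splitting gives maps
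$$\lambda_n:H^1(\mathbb Q,V_z(n))\to H^1(\mathbb Q_p,E(\chi^n\kappa)).$$

**Lemma 7.1.** *If $z\ne0$, then $\lambda_n\neq0$ for all but finitely many $n$ in some odd residue class modulo $p-1$.*

### Results quoted for Lemma 7.1

Let $X'$ be the $\mu_{p-1}$-eigencomponent of $X^-$ through which $z$ factors. Let $\mathfrak h$ be the corresponding Eisenstein component of Hida's cuspidal ordinary Hecke algebra of tame level one, with Eisenstein ideal $I$. Let $\mathcal T$ be the $\mathfrak h$-component of
$$\varprojlim_r H^1_{\text{ét}}(X_1(p^r)_{\overline{\mathbb Q}},\mathbb Z_p(1))=\varprojlim_r H_1(X_1(p^r)(\mathbb C),\mathbb Z_p).$$
Superscripts $\pm$ refer to complex conjugation. The two components excluded in the references below have $X'=0$.

The first three facts are due to Mazur–Wiles, Ohta and Sharifi. See [FK, §§1, 6] and [Sh2, §§1–2].

**(a)** The ring $\mathfrak h/I$ is the quotient of a one-variable Iwasawa algebra by a characteristic power series of $X'(1)$.

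**(b)** There is an exact sequence of $\mathfrak h[\mathcal G]$-modules
$$0\to P\to\mathcal T/I\mathcal T\to Q\to0.$$
The action on $P=\mathcal T^+/I\mathcal T^+$ is trivial. The module $Q$ is free of rank one over $\mathfrak h/I$. The action on $Q$ is by an odd character $\eta$ of $\Gamma$ whose values generate $\mathfrak h/I$, and $\mu_{p-1}$ acts on $X'$ by $\eta^{-1}$. The unramified $D$-quotient $\mathcal T_{\rm quo}$ of $\mathcal T$ satisfies $P\xrightarrow{\sim}\mathcal T_{\rm quo}/I\mathcal T_{\rm quo}$, which splits the sequence over $D$.

**(c)** For an unramified module $M$, put $\mathbf D(M)=(M\hat\otimes W(\overline{\mathbb F}_p))^{\rm Frob=1}$. This functor is exact, and $\mathbf D(\mathcal T_{\rm quo})$ is the faithful $\mathfrak h$-module of $\Lambda$-adic cusp forms. The module $\mathcal T^-$ is free of rank one over $\mathfrak h$. For a generator $x$, Ohta's twisted Poincaré pairing gives an $\mathfrak h$-isomorphism
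$$((x,\cdot)):\mathcal T^+\to\mathbf D(\mathcal T_{\rm quo}).$$

Let $\mathcal L\in\mathcal T[[\mathbb Z_p^\times]]$ be the Mazur–Kitagawa measure. Its value on $a+p^j\mathbb Z_p$ is $U_p^{-j}$ times the projection of the modular symbol $\{\infty,a/p^j\}$. Let $\mathcal L^+$ be its projection to $\mathcal T^+[[\mathbb Z_p^\times]]$.

For unramified $M$, the Coleman map $\operatorname{Col}$ sends $H^1_{\rm Iw}(\mathbb Q_p,M)$ to $\mathbf D(M)[[\Gamma]]$, localized at the non-zero-divisors of $\Lambda$. It is functorial in $M$, and we normalize the cyclotomic variable so that it is $\Lambda$-linear.

The last fact is Fukaya and Kato's construction of the zeta map and their reciprocity law for it [FK, §§3.2–3.3, 4.2–4.4]. Their work on Sharifi's conjecture applies this map to $\mathcal T^+$. We apply it to $x\in\mathcal T^-$.

**(d)** There is a Beilinson–Kato class $\mathbf z\in H^1_{\rm Iw}(\mathcal T)$, supported on the even characters of $\Gamma$, whose image in $H^1_{\rm Iw}(\mathbb Q_p,\mathcal T_{\rm quo})$ satisfies
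$$\operatorname{Col}(\mathbf z)=\mu\cdot((x,\mathcal L^+)).$$
Here $\mu\in\mathfrak h[[\Gamma]]$ clears the denominator of the zeta map (see also [FKS]). It remains a non-zero-divisor under every specialization $\mathfrak h/I\to E$.

### Proof of Lemma 7.1

*The values of $\mathcal L$ generate $\mathcal T$ over $\mathfrak h$.* Apply the Atkin–Lehner involution to Manin's generators. This shows that $H_1(X_1(p^r),\text{cusps};\mathbb Z_p)$ is generated under the diamond operators by $\{\infty,0\}$ and the symbols $\{\infty,a/p^j\}$ with $p\nmid a$ and $j\ge1$. After ordinary projection, the latter symbols have zero boundary. The boundary of $\{\infty,0\}$ generates a free module over the group ring of diamond operators. So the latter symbols generate the ordinary cuspidal part at every level.

*Nonvanishing for the extensions coming from $\mathcal T$.* The locally split sequence in (b) defines a $\Gamma$-equivariant map
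$$\Upsilon:X'\to\operatorname{Hom}_{\mathfrak h}(Q,P)\cong P,$$
where $\Gamma$ acts on the target by $\eta^{-1}$. Let $\varphi:P\to E$ be a nonzero $\mathfrak h$-eigenfunctional, and let $\kappa_\varphi$ be the corresponding specialization of $\eta^{-1}$. Specializing (b) and pushing out along $\varphi$ gives a map
$$\mathcal T\to V_{\varphi\Upsilon}\otimes\kappa_\varphi^{-1}.$$
Its composite with the local projection to $E$ is $\mathcal T\to\mathcal T_{\rm quo}\to P\xrightarrow{\varphi}E$.

By (c), (d) and the generation statement, the image of $\mathbf z$ under this local projection has nonzero Coleman image on some even component of $\Lambda$. It is therefore non-torsion on that component. So its specialization in $H^1(\mathbb Q_p,E(a))$ is nonzero for all but finitely many characters $a$ of the component. Taking $a=\chi^n\kappa_\varphi$ proves the conclusion of the lemma for $V_{\varphi\Upsilon}$.

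*Every $z$ arises in this way.* If $\varphi\Upsilon=0$, then $V_{\varphi\Upsilon}$ splits globally, and the conclusion just proved contradicts (5). So no nonzero eigenfunctional kills the image of $\Upsilon$. This image spans an $\mathfrak h$-submodule, and hence $\Upsilon\otimes E$ is surjective.

We finish with the Fitting ideal argument of Mazur–Wiles and Ohta. Since $\mathcal T^+$ is faithful over $\mathfrak h$, the Fitting ideal of $P$ over $\mathfrak h/I$ is zero. By (a), $(\mathfrak h/I)\otimes E$ is a product of rings $E[Y]/(Y^e)$. A module over such a ring with zero Fitting ideal has dimension at least $e$. Hence
$$\dim P\otimes E\ \ge\ \dim(\mathfrak h/I)\otimes E\ =\ \dim X'\otimes E.$$
So $\Upsilon\otimes E$ is bijective, and $z=\varphi\Upsilon$ for some eigenfunctional $\varphi$. ∎

### Proof of Proposition 4.1

Fix an odd $\kappa\in\mathcal K$. Let $Y(V)$ be the sum of the generalized eigenspaces of $Z^\infty(V)$ for the characters in $\chi^{q\mathbb Z}\kappa^{-1}$. The functor $Y$ preserves surjections. By Lemma 2.1, every Tate representation is a quotient of a sum of twists of the modules $V_m=\mathfrak A/\mathfrak A_{>m}$. So it suffices to show that $Y(V_m)=0$ for all $m$.

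Suppose not. Then there is a nonzero compatible system $f_m\in Y(V_m)$. Let $j$ be least with $f_j\ne0$. For $m\geq j$, the cocycle $f_m$ takes values in $\mathfrak A_{\ge j}/\mathfrak A_{>m}$. Choose a word $w$ of degree $j$ such that the $w$-coordinate of $f_j$ is nonzero.

For odd positive $n\in q\mathbb Z$, let $W_n$ be the nonsplit extension of $E$ by $E(n)$. Killing all words except $w$ and $\sigma_nw$ maps $\mathfrak A_{\ge j}/\mathfrak A_{>j+n}$ onto $W_n(j)$. After untwisting, the $w$-coordinate of $f_j$ is thus an element of $Z(E)$ that lifts to every $Z(W_n)$. By (1), it lies in the generalized $\kappa^{-1}$-eigenspace.

The elements with this lifting property form a $\Gamma$-stable space. So there is a nonzero $\kappa^{-1}$-eigenvector $z\in Z(E)$ that lifts to every $Z(W_n)$. By (1), $\kappa^{-1}$ does not occur in $Z(E(n))$, so the lift can be chosen to be an eigenvector too.

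This lift extends to a cocycle $\mathcal G\to W_n\otimes\kappa$ that vanishes on $D$. We obtain a representation $C$ of $\mathcal G$ of the form
$$\begin{pmatrix}\chi^n\kappa&*&u\\0&\kappa&z\\0&0&1\end{pmatrix},\qquad u|_D=z|_D=0,$$
whose upper left $2\times2$ block is nonsplit.

The representation $C^\vee\otimes\chi^n\kappa$ is an extension of $E$ by $V_z^\vee\otimes\chi^n\kappa\cong V_z(n)$. Its class $c\in H^1(\mathbb Q,V_z(n))$ has nonzero image in the one-dimensional space $H^1(\mathbb Q,E(n))$. Also $\lambda_n(c)=0$, because the line $E(\chi^n\kappa)$ is a direct summand of $C^\vee\otimes\chi^n\kappa$ over $D$.

The character $\chi^n\kappa$ is even. By (5), $c$ therefore spans $H^1(\mathbb Q,V_z(n))$ for all but finitely many odd positive $n\in q\mathbb Z$, and $\lambda_n=0$ for those $n$. Every odd residue class modulo $p-1$ contains infinitely many of them. This contradicts Lemma 7.1. ∎

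This completes the proofs of Theorems 2 and 1.
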